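# On perfect correctness and circuit lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask when decryption errors can be removed from an arbitrary public-key encryption scheme. The general method of Bitansky and Vaikuntanathan assumes that E requires *nondeterministic* circuits of exponential size. We show that a black-box compiler making every efficient scheme perfectly correct exists if and only if truth tables of exponential *deterministic* circuit complexity can be generated in polynomial time with zero error. The standard assumption of Impagliazzo and Wigderson is therefore sufficient, and so is any exponentially hard one-way function. Conversely, any such compiler implies NEXP ⊄ P/poly. The same hypothesis removes errors from obfuscators and yields noninteractive commitments from any one-way function, which weakens the assumption of Barak, Ong and Vadhan.

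## 1. Introduction

### 1.1. Perfect correctness from approximate correctness

Consider a public-key encryption scheme whose decryption algorithm occasionally returns the wrong message. Repetition makes this event exponentially rare, which is enough when keys and ciphertexts are generated honestly. It is not enough when a participant can choose its own coins, since a single bad choice may then be exploited. We call a scheme *perfectly correct* if it decrypts correctly for every choice of coins.

Goldreich, Goldwasser and Halevi (1997) removed the errors of one particular lattice scheme. Dwork, Naor and Reingold (2004) treated arbitrary schemes and confined the errors to a negligible fraction of the keys. Bitansky and Vaikuntanathan (2017) removed the remaining errors under a strong complexity assumption. For obfuscation and functional encryption, Asharov et al. (2019) replaced that assumption by learning with errors. Two questions remain for general encryption: is any additional assumption needed, and if so, which one?

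We answer both for compilers that use the given scheme as a black box of known size. Section 1.2 recalls the earlier construction and states our main result, and Section 1.3 describes its applications. Necessity is proved in Section 2 and sufficiency in Section 3. Section 4 discusses the scope of the results.

### 1.2. Removing errors by derandomization

The best previous result is the following.

**Theorem 1.1** [Bitansky and Vaikuntanathan (2017)]. *Assume that one-way functions exist, and that some function computable in time $2^{O(\ell)}$ has nondeterministic circuit complexity $2^{\Omega(\ell)}$. Then a scheme that is secure under parallel repetition, and is correct on every input with probability noticeably above $1/2$, can be made perfectly correct.*

The construction runs many copies of the scheme and takes a majority. The coins of each copy are a pseudorandom string plus a fixed shift, following the reverse randomization of Naor (1991). A shift is bad if *some* seed leads to an error. This is an NP condition, so the shifts must fool nondeterministic circuits.

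For $N=2^\ell$ and $x\in\{0,1\}^N$, let $\mathrm{CC}(x)$ be the smallest number of gates in a deterministic circuit with truth table $x$. Gates are arbitrary functions of two bits, and constants are free.

**Hypothesis (H).** There are $\varepsilon>0$ and a probabilistic polynomial-time algorithm $\mathcal T$ with the following property. For every large enough power of two $N$, the algorithm $\mathcal T(1^N)$ outputs $\bot$ with probability at most $1/2$, and otherwise outputs some $x\in\{0,1\}^N$ with $\mathrm{CC}(x)\ge N^\varepsilon$.

A random string has high complexity with high probability, so the content of (H) is that $\mathcal T$ is never wrong. The hypothesis holds if some language in $\mathrm E=\mathrm{DTIME}(2^{O(\ell)})$ requires circuits of size $2^{\Omega(\ell)}$ at all large lengths. This is the assumption under which Impagliazzo and Wigderson (1997) proved P = BPP. It follows from the assumption of Theorem 1.1, and the converse is not known.

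A $(c,\delta)$-compiler, defined precisely in Section 2.1, is a black-box transformation that makes every scheme of size $n^c$ and error $\delta$ perfectly correct while preserving its security.

**Theorem 1.2.** *The following statements are equivalent.*

(a) *Hypothesis (H) holds.*

(b) *For every integer $c\ge1$ there exists a $(c,1/3)$-compiler.*

(c) *There exists a $(2,2^{-n})$-compiler.*

The theorem itself is unconditional. The implication from (b) to (c) is immediate, and the other two are Theorems 2.1 and 3.1.

To avoid nondeterminism, we derive the coins of all copies from a single key of a pseudorandom function. The key is short enough to be wired into a deterministic test. The test also needs the index of the copy, which is possible because the generator of Nisan and Wigderson (1994) remains pseudorandom when its seed is revealed [Kinne, van Melkebeek and Shaltiel (2012)].

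For the converse, we efficiently sample a run in which the compiled scheme errs. We then plant the oracle answers of that run in a correct scheme, which changes that scheme only on a rare event. If those answers had a small circuit, the planted scheme would be efficient and the compiler would fail on it.

The closest earlier argument is that of Mahmoody and Pass (2012), who used partially fixed oracles to separate noninteractive commitments from one-way functions. Brakerski et al. (2011) also exploited perfect correctness, in an attack on key agreement with a random oracle. Neither argument concerns the circuit size of the modified oracle. To obtain (H), we must control this size and also find the erroneous run in polynomial time.

### 1.3. Applications

A noninteractive commitment consists of one message that hides a bit computationally and can never be opened to both values. Barak, Ong and Vadhan (2007) built such commitments from any one-way function, again assuming exponential hardness for nondeterministic circuits. Theorem 3.2 obtains them under (H), and Theorem 3.3 does the same for perfectly correct obfuscation.

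Hardness for deterministic circuits is already provided by sufficiently strong cryptography, as Lemma 3.2 shows. In particular, *every exponentially hard one-way function yields a noninteractive commitment*, with no injectivity or separate derandomization assumption. To our knowledge, this was not known.

## 2. Necessity of hard truth tables

### 2.1. Implementations and compilers

Throughout, $n$ is the security parameter and messages are single bits.

**Definition 2.1.** An *implementation* is a tuple $O=(\mathsf{Gen},\mathsf{Enc},\mathsf{Dec},F)$ of functions on bit strings of fixed lengths, with $F:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$. These lengths form its *format*. Its *size* is the largest circuit size of the four functions. Its *error* is
$$
\max_{m\in\{0,1\}}\ \mathbb P_{\rho,r}\big(\mathsf{Dec}(sk,\mathsf{Enc}(pk,m;r))\neq m\big),\qquad (pk,sk)=\mathsf{Gen}(\rho).
$$

The function $F$ is a candidate pseudorandom function. Providing it can only help a compiler, and Corollary 3.1 shows that it is not an additional assumption.

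There are two security games. In the *encryption game*, the adversary receives $(pk,\mathsf{Enc}(pk,m;r))$ and guesses the uniform bit $m$. In the *function game*, it has oracle access either to $F(s,\cdot)$ for a uniform key $s$ or to a uniformly random function, each with probability $1/2$, and guesses which. Its *signed advantage* is $\beta=2\,\mathbb P(\text{correct guess})-1$, and its *advantage* is $|\beta|$.

**Definition 2.2.** A *$(c,\delta)$-compiler* is a triple $(\mathsf{Gen}^*,\mathsf{Enc}^*,\mathsf{Dec}^*)$ of probabilistic oracle algorithms. They receive $1^n$ and a format whose lengths are at most $n^c$, and they run in polynomial time for every oracle $O$ of that format. There must be a polynomial $p$ and probabilistic oracle algorithms $R_1,R_2$, each making at most $p(n)$ calls, such that the following hold for all large $n$.

(i) If $O$ has size at most $n^c$ and error at most $\delta$, then the compiled scheme is perfectly correct.

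(ii) Let $O$ have error at most $\delta$ and any size. If a function $A$ guesses a uniform plaintext from the compiled public key and ciphertext with probability at least $3/4$, then either $R_1^{O,A}$ has advantage at least $1/p(n)$ in the encryption game, or $R_2^{O,A}$ does in the function game.

Condition (ii) is a weak form of black-box security, which makes the necessity result stronger. The compiler of Section 3 has efficient reductions that handle every nonnegligible advantage. Condition (i) concerns only efficient implementations, so it allows constructions such as that of Theorem 1.1.

### 2.2. Sampling an error

We test the compiler on an ideal implementation. Let $\lambda=2n$. Let $\omega$ be a table of independent uniform *cells*
$$
g(x)\in\{0,1\}^\lambda,\qquad M(u,v)\in\{0,1\},\qquad F(s,i)\in\{0,1\},
$$
indexed by $x,u,v\in\{0,1\}^\lambda$ and $s,i\in\{0,1\}^n$. Define
$$
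\begin{aligned}
\mathsf{Gen}(\rho)&=(g(\rho),\rho),\\
\mathsf{Enc}(pk,m;r)&=\big(g(r),\ m\oplus M(pk,g(r))\big),\\
\mathsf{Dec}(sk,(u,w))&=w\oplus M(g(sk),u).
\end{aligned}
\tag{2.1}
$$
This implementation has error zero for every $\omega$. The *seed* of a call is the argument of $g$ in (2.1). Each call reads at most two cells, and the caller can learn both with at most one additional call to $\mathsf{Gen}$.

**Lemma 2.1.** *Let $B$ make polynomially many calls to the ideal implementation, and let it depend on auxiliary randomness $\xi$ that is independent of $\omega$. If $\beta(\omega,\xi)$ is its signed advantage in either game, then $\mathbb E\beta^2\le \mathrm{poly}(n)\,2^{-n}$.*

*Proof.* We first bound $|\mathbb E\beta|$ for an algorithm making $Q$ calls. Except when $\rho=r$, the encryption game can be generated as follows. Draw $\rho,r,pk,u,w,m$ independently, give $(pk,(u,w))$ to the adversary, and overwrite three cells of an independent table by
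$$
g(\rho)=pk,\qquad g(r)=u,\qquad M(pk,u)=w\oplus m .
$$
Without the overwriting, the adversary's view is independent of $(m,\rho,r)$. It reads one of these cells only if some seed $x$ satisfies $x\in\{\rho,r\}$ or $g(x)\in\{pk,u\}$, which has probability at most $4Q2^{-\lambda}$. In the function game, the two cases coincide until the adversary calls $F$ directly on the key $s$, which has probability at most $Q2^{-n}$. Hence $|\mathbb E\beta|=O((Q+1)2^{-n})$ in both games.

We now use the device of Brakerski and Goldreich (2011). Let $B'$ first simulate the whole game against $B$, generating the challenge itself. It then runs $B$ with fresh coins in the real game, and reverses the answer if $B$ lost the simulation. Given $(\omega,\xi)$, the signed advantage of $B'$ is $\beta^2$. The first bound, applied to $B'$, gives the result. ∎

Fix a $(2,2^{-n})$-compiler. Let the polynomial $q=q(n)\ge1$ bound the number of calls made by each of its three algorithms.

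A *faulty list* is a list $L$ of at most $3q$ distinct calls in the format of (2.1), each with an answer, that has the following property. For some message and some coins, the successive runs of $\mathsf{Gen}^*$, $\mathsf{Enc}^*$ and $\mathsf{Dec}^*$ with answers taken from $L$ make only listed calls and decrypt incorrectly.

**Lemma 2.2.** *There is a probabilistic polynomial-time algorithm that always outputs either a faulty list or $\bot$, and that outputs a faulty list with probability at least $1/25$ for all large $n$.*

*Proof.* The idea is to withhold from $\mathsf{Dec}^*$ the information that only the owner of the secret key could obtain. If decryption then fails often, we have found errors. If it still succeeds, an eavesdropper can imitate it, which contradicts security. The eavesdropper learns likely queries in the manner of Impagliazzo and Rudich (1989) and Barak and Mahmoody (2009).

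*The experiment.* Put $K=100q$ and sample $\omega$ lazily.

1. Run $\mathsf{Gen}^*$. Let $V$ consist of its coins and the cells it reads, with their values. Thus $V$ determines the keys $(PK,SK)$ and contains at most $2q$ cells.
2. Draw $i$ uniformly from $\{0,\dots,K-1\}$. Run $\mathsf{Enc}^*(PK,\cdot)$ independently $i$ times on uniform bits. Let $\Lambda$ be the cells read, with their values.
3. Draw a uniform bit $m$ and compute $C\leftarrow\mathsf{Enc}^*(PK,m)$.
4. Run $\mathsf{Dec}^*(SK,C)$ with one modification. Call a seed $x$ *private* if the cell $g(x)$ belongs to $V\setminus\Lambda$. In a call with a private seed, any $M$-cell outside $V$ is taken to be $0$.

The algorithm outputs the calls and answers of steps 1, 3 and 4 if step 4 does not return $m$ and no call has received two different answers. Otherwise it outputs $\bot$. Any list that it outputs is faulty.

Within step 4, the answer is a function of the call. A modified answer belongs to a call with a private seed and an $M$-cell outside $V$. Such a call was not made in step 1, and it was made in step 3 only if that step read a cell of $V\setminus\Lambda$. Among $K$ successive independent encryptions, at most $2q$ can be the first to read some cell of $V$. As $i$ is uniform, an inconsistency has probability at most $2q/K=1/50$.

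Let $\eta$ be the probability that step 4 does not return $m$. It suffices to prove that $\eta\ge3/50$ for all large $n$. Suppose that $\eta<3/50$.

*The eavesdropper.* Given $(PK,C)$, she performs step 2 and obtains $\Lambda$. She draws $j$ uniformly from $\{1,\dots,K\}$ and performs $j$ trials. Let $Z$ be her history before a trial. It consists of $PK$, her previous random choices, and the cells she has read, but it does not include $C$. We also write $Z$ for that set of cells.

In a trial, she draws $V'$ from the conditional law of $V$ given $Z$. She then obtains a ciphertext. In the first $j-1$ trials she encrypts a fresh uniform bit, and in the last trial she takes $C$. She runs $\mathsf{Dec}^*$ on this ciphertext with the secret key determined by $V'$, using these rules:

- Cells of $V'$ take the values recorded in $V'$.
- In a call whose seed is private for $V'$, an $M$-cell outside $V'$ is $0$.
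- All other cells take their true values.

She returns the result of the last trial. If a conditional law is undefined, she returns $0$.

She can obtain every true value that she needs. This is immediate for the cells of $g$ and $F$. A true $M$-cell is needed only in a call whose seed is not private. The $g$-cell of that seed lies either outside $V'$ or in $\Lambda$, so it has its true value, and making the same call to the oracle reveals the $M$-cell. She therefore makes $O(q^2)$ calls in all.

*Her success probability.* The ciphertext $C$ comes from an independent encryption of a uniform bit. If we count that encryption as part of the last trial, this trial has the same law as an ordinary one. At most $2q$ of $K$ successive ordinary trials can read a new cell of $V$. Hence the probability $\alpha$ that the last trial reads a true cell in $V\setminus Z$ satisfies
$$
\alpha\le 2q/K=1/50 .
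$$

Given $Z$, the variables $V$ and $V'$ are independent and identically distributed. Given $(Z,V,V')$, the cells outside $Z\cup V$ are independent and uniform, since they have not been read. We can thus write $\omega$ as a table $\tilde\omega$ overwritten by $V$, where $\tilde\omega$ agrees with $Z$, is uniform elsewhere, and is conditionally independent of $(V,V')$ given $Z$.

Consider three versions of the last trial, with the same message and coins, in which the role of the true table is played by

$$
\text{(A) }\ \omega,\qquad \text{(B) }\ \tilde\omega,\qquad \text{(C) }\ \tilde\omega\text{ overwritten by }V'.
$$

Versions (A) and (B) coincide until a cell of $V\setminus Z$ is read from that table. This event has probability $\alpha$ in both versions.

Decryption always gives priority to $V'$. So (B) and (C) differ only if the encryption in (B) reads a cell of $V'\setminus Z$. Given $Z$, that encryption is independent of $(V,V')$. Exchanging $V$ and $V'$ shows that this event has probability at most $\alpha$.

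In (C), the triple formed by $Z$, $V'$ and the table has the law of $(Z,V,\omega)$, and the trial consists exactly of steps 3 and 4. It therefore returns $m$ with probability $1-\eta$. The eavesdropper consequently succeeds with probability at least
$$
1-\eta-2\alpha>9/10 .
$$

*The contradiction.* Let $\xi$ specify her randomness independently for every possible input. For fixed $(\omega,\xi)$ she is a function $A$. By Markov's inequality, $A$ succeeds with probability at least $3/4$ for a set of pairs $(\omega,\xi)$ of probability at least $3/5$. By (ii), the signed advantages of $R_1$ and $R_2$ then satisfy
$$
\mathbb E(\beta_1^2+\beta_2^2)\ge \frac{3}{5p(n)^2}.
$$
Including the calls made by $A$, each reduction makes $O(pq^2)$ calls. This contradicts Lemma 2.1 for large $n$. ∎

### 2.3. From errors to lower bounds

**Theorem 2.1.** *If a $(2,2^{-n})$-compiler exists, then (H) holds.*

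*Proof.* Let $L$ be any faulty list. Define an implementation $O_L$, in the format of (2.1), that answers the listed calls according to $L$ and all other calls by
$$
\mathsf{Gen}(\rho)=(\rho,\rho),\qquad \mathsf{Enc}(pk,m;r)=(r,m),\qquad \mathsf{Dec}(sk,(u,w))=w,\qquad F=0 .
$$
An execution of this scheme with key-generation coins $\rho$ can err only if it makes a listed call. The first listed call that it makes has $\rho$ as its first argument. Only $3q$ values of $\rho$ can therefore lead to an error, and for large $n$ the error of $O_L$ is at most
$$
3q\,2^{-2n}\le2^{-n}. \tag{2.2}
$$
The compiled scheme is not perfectly correct on $O_L$, because $L$ is faulty. By (i), the size of $O_L$ exceeds $n^2$.

Write $L$ as an array with one row of $O(n)$ bits for each call and its answer, sorted by call. Repeat the last row and append zero columns until both dimensions are powers of two. The array is then a truth table $x_L$ of length at most $n^b$, for a constant $b$.

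Suppose that $\mathrm{CC}(x_L)\le\sqrt n$. Then a row can be computed from its index with $O(n^{3/2})$ gates. Binary search locates a call using $O(\log n)$ rows, so $O_L$ has size $O(n^{3/2}\log n)$. This is less than $n^2$ for large $n$. We conclude that, for large $n$, *every* faulty list satisfies $\mathrm{CC}(x_L)>\sqrt n$.

Given a power of two $N$, put $n=\lfloor N^{1/b}\rfloor$ and run the algorithm of Lemma 2.2 twenty times. If it returns a list $L$, output $x_L$ extended to length $N$ by dummy variables. The failure probability is at most $(24/25)^{20}<1/2$, and (H) holds with $\varepsilon=1/(3b)$. ∎

The proof also gives an unconditional separation.

**Corollary 2.1.** *No $(2,2^{-n})$-compiler satisfies condition (i) for implementations of unrestricted size.*

Indeed, a faulty list exists by Lemma 2.2, and the corresponding implementation satisfies (2.2).

## 3. Existence under the hypothesis

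### 3.1. Case of encryption

We use two published results. Logarithms are in base two.

*Hardness amplification* [Sudan, Trevisan and Vadhan (2001)]. There is a constant $\kappa$ with the following property. From $x\in\{0,1\}^{2^\ell}$ and an integer $2\le w\le2^\ell$, one can compute in time $2^{O(\ell)}$ the truth table of a function $v:\{0,1\}^h\to\{0,1\}$, with $\ell\le h\le\kappa\ell$. If a circuit of size $\sigma\ge1$ agrees with $v$ on a fraction $1/2+1/w$ of its inputs, then $\mathrm{CC}(x)\le\sigma(w\ell)^\kappa$.

*Designs* [Nisan and Wigderson (1994)]. If $\log t\le h=O(\log t)$, one can construct in time $\mathrm{poly}(t)$ sets $I_1,\dots,I_t\subset\{1,\dots,d\}$ of cardinality $h$, with $d=O(\log t)$ and pairwise intersections of size at most $\log t$.

The next lemma is the seed-extending property observed by Kinne, van Melkebeek and Shaltiel (2012). We include its short proof.

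**Lemma 3.1.** *For every $\varepsilon>0$ there is an integer $a$ such that the following holds for all large $t$. Let $N=2^{\lceil a\log t\rceil}$. From any $x\in\{0,1\}^N$ with $\mathrm{CC}(x)\ge N^\varepsilon$, one can compute in time $\mathrm{poly}(t)$ strings $z_j\in\{0,1\}^t$, indexed by $j\in\{0,1\}^d$ with $d=O(\log t)$, such that every circuit $P$ of size at most $t$ satisfies*
$$
\big|\,\mathbb P_j\big(P(j,z_j)=1\big)-\mathbb P_{j,z}\big(P(j,z)=1\big)\,\big|\le 1/10 . \tag{3.1}
$$
*Here $j$ and $z$ are independent and uniform.*

*Proof.* Take $a\ge\max\{2,(\kappa+4)/\varepsilon\}$. Construct $v$ from $x$ with $w=10t$, and set $z_j=(v(j|_{I_1}),\dots,v(j|_{I_t}))$.

Suppose that (3.1) fails. Replace the bits of $z_j$ by uniform bits one at a time, always leaving $j$ visible. For some $i$, this gives a predictor of $v(j|_{I_i})$ from $j$, the first $i-1$ bits of $z_j$, and independent random bits. The predictor has size $t+O(1)$ and succeeds with probability at least $1/2+1/(10t)$.

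Fix the random bits and the coordinates of $j$ outside $I_i$ so that this probability does not decrease. Each earlier bit of $z_j$ now depends on at most $\log t$ variables, and so has a circuit of size $O(t\log t)$. We obtain a circuit of size at most $t^3$ agreeing with $v$ on a fraction $1/2+1/w$ of its inputs. Thus
$$
\mathrm{CC}(x)\le t^3(10t\log N)^\kappa<t^{\kappa+4}\le N^\varepsilon,
$$
a contradiction. ∎

**Theorem 3.1.** *If (H) holds, then a $(c,1/3)$-compiler exists for every integer $c\ge1$. Its reductions run in polynomial time, and they turn an advantage $\gamma$ against the compiled scheme into an advantage at least $(\gamma-2^{-n})/\mathrm{poly}(n)$ in one of the two games.*

*Proof.* Put $S=n^c$ and $t=S^3$. Take $N$ and $d$ from Lemma 3.1, and let $k=2^d$, which is polynomial in $n$. For large $n$, a pair $(j,i)$ with $j\in\{0,1\}^d$ and $1\le i\le S$ can be encoded in $n$ bits. Write
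$$
F[s,j]=\big(F(s,(j,1)),\dots,F(s,(j,S))\big).
$$
For $z\in\{0,1\}^t$, let $z'$ and $z''$ be its first two blocks of $S$ bits. An algorithm that needs fewer than $S$ coins uses a prefix of those supplied.

*Construction.* The algorithm $\mathsf{Gen}^*$ runs $\mathcal T(1^N)$ up to $n$ times. If every run fails, both keys are $\bot$ and messages are sent in the clear. Otherwise it computes the strings $z_j$, draws one key $s\in\{0,1\}^n$, and sets
$$
(pk_j,sk_j)=\mathsf{Gen}\big(F[s,j]\oplus z_j'\big),\qquad PK=(pk_j,z_j'')_j,\qquad SK=(sk_j)_j .
$$
To encrypt $m$, the algorithm $\mathsf{Enc}^*$ draws one fresh key $\bar s$ and outputs
$$
C_j=\mathsf{Enc}\big(pk_j,m;\ F[\bar s,j]\oplus z_j''\big),\qquad j\in\{0,1\}^d .
$$
The algorithm $\mathsf{Dec}^*$ returns the majority of the bits $\mathsf{Dec}(sk_j,C_j)$.

*Correctness.* Transmission in the clear is always correct. In the other case, the table supplied by $\mathcal T$ is hard with certainty, so (3.1) holds.

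Fix arbitrary $s,\bar s$ and $m$. Let $P(j,z)=1$ when the original scheme fails to decrypt $m$ with key-generation coins $F[s,j]\oplus z'$ and encryption coins $F[\bar s,j]\oplus z''$. With $s,\bar s,m$ wired in, $P$ is a deterministic circuit of size $O(S^2)\le t$.

For each fixed $j$ and uniform $z$, the two strings of coins are independent and uniform. Hence $\mathbb P_{j,z}(P(j,z)=1)\le1/3$. By (3.1), the fraction of copies that decrypt incorrectly is at most
$$
1/3+1/10<1/2 .
$$
The majority is therefore correct for every $s,\bar s$ and $m$.

*Security.* Let $\beta_0$ be the adversary's signed advantage when its guess is replaced by a uniform bit whenever $PK=\bot$. Then $|\beta_0|\ge\gamma-2^{-n}$. Define $\beta_1$ by also replacing $F(s,\cdot)$ with a random function, and $\beta_2$ by replacing both $F(s,\cdot)$ and $F(\bar s,\cdot)$ with independent random functions.

The reduction $R_2$ chooses one of these two replacements uniformly and simulates the corresponding experiment with its challenge oracle. It guesses "pseudorandom" exactly when the adversary wins. Its signed advantage is $(\beta_0-\beta_2)/4$.

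After both replacements, the adversary sees $k$ independent keys and encryptions of the same bit, independently of the shifts. The reduction $R_1$ places its challenge at a uniform position, with encryptions of $1$ before it and of $0$ after it, and returns the adversary's guess. The resulting sum telescopes, so its signed advantage is $\beta_2/k$.

One of the two advantages is thus at least $|\beta_0|/(k+4)$. ∎

This completes the proof of Theorem 1.2. For the finitely many small values of $n$ not covered above, the constructions of this section can send their input in the clear.

**Corollary 3.1.** *Under (H), if there is a public-key encryption scheme that is secure against chosen-plaintext attacks and has error at most $1/3$, then there is a perfectly correct one.*

*Proof.* The ensembles $(pk,\mathsf{Enc}(pk,0))$ and $(pk,\mathsf{Enc}(pk,1))$ are efficiently samplable and computationally indistinguishable. Their statistical distance is at least $1/3$, since an unbounded observer can draw $sk$ from its conditional law given $pk$ and decrypt. Such a pair of ensembles yields a pseudorandom generator [Goldreich (1990)], and hence a pseudorandom function $F$ [Goldreich, Goldwasser and Micali (1986)]. Apply Theorem 3.1 with $n^c$ bounding the size and format of the resulting implementation. ∎

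### 3.2. Case of commitments and obfuscation

One-way functions imply pseudorandom functions [Håstad et al. (1999), Goldreich, Goldwasser and Micali (1986)]. Fix such a function $F$, with circuits of size at most $n^c$.

**Theorem 3.2.** *If one-way functions exist and (H) holds, then there is a noninteractive bit commitment that is computationally hiding and perfectly binding.*

*Proof.* We modify the scheme of Naor (1991) by using a hard truth table in place of the receiver's random string. Let $N$ be the smallest power of two with $N^\varepsilon>2n^c+1$.

The sender draws coins $\tau$ for $n$ runs of $\mathcal T(1^N)$. If all runs fail, its commitment to $b$ is $(\tau,b)$. Otherwise, let $x$ be the first table produced. The sender draws $s$ and sends $(\tau,y)$, where
$$
y_i=F(s,i)\oplus b\,x_i,\qquad i\in\{0,1\}^{\log N},
$$
and $i$ is padded with zeros to $n$ bits. To open, it reveals $(b,s)$. The receiver recomputes the commitment from $\tau$, $b$ and $s$.

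The first case has probability at most $2^{-n}$, and in the second case $y$ is pseudorandom given $\tau$. The scheme is therefore hiding.

Binding is immediate in the first case. In the second, $\mathrm{CC}(x)\ge N^\varepsilon$ for *every* choice of $\tau$, including a dishonest one. Openings $(0,s)$ and $(1,\bar s)$ of the same commitment would give $x_i=F(s,i)\oplus F(\bar s,i)$ for all $i$. Then $\mathrm{CC}(x)\le2n^c+1$, a contradiction. ∎

**Theorem 3.3.** *Assume that one-way functions exist and that (H) holds. Let $\mathsf{Obf}$ be an indistinguishability obfuscator such that $\mathbb P_r(\mathsf{Obf}(\Gamma;r)(y)=\Gamma(y))\ge2/3$ for every circuit $\Gamma$ and input $y$. Then a perfectly correct indistinguishability obfuscator exists.*

*Proof.* We may assume that $\Gamma$ has a description of length at most $n$. Let $S$ be a polynomial bound on the running time of $\mathsf{Obf}$. Generate the strings $z_j$ as in Theorem 3.1, for a polynomial $t$ specified below, and output $\Gamma$ if their generation fails. Otherwise draw one key $s$ and output the circuit computing the majority of
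$$
\mathsf{Obf}\big(\Gamma;\ F[s,j]\oplus z_j'\big),\qquad j\in\{0,1\}^d .
$$
For fixed $\Gamma,y,s$, a deterministic circuit of polynomial size tests whether $\mathsf{Obf}(\Gamma;F[s,j]\oplus z')(y)\ne\Gamma(y)$. Choose $t$ to bound this size. By (3.1), fewer than half of the copies err at $y$, for every $\Gamma,y,s$.

For security, replace $F(s,\cdot)$ by a random function. The copies become independent obfuscations, and a hybrid argument changes them one at a time from $\Gamma$ to any equivalent circuit of the same size. ∎

### 3.3. Strength of the hypothesis

**Lemma 3.2.** *Let $f$ be computable in polynomial time. Suppose that for some $\gamma>0$ and all large $\ell$, no circuit of size $2^{\gamma\ell}$ inverts $f$ on all of $f(\{0,1\}^\ell)$. Then (H) holds with a deterministic algorithm $\mathcal T$. In particular, (H) follows from any one-way function that is secure against circuits of size $2^{\Omega(\ell)}$.*

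*Proof.* Encode the values of $f$ on $\{0,1\}^\ell$ as integers of $\mathrm{poly}(\ell)$ bits. There are fewer than $2^{2\ell}$ differences between distinct values, and each has at most $\mathrm{poly}(\ell)$ prime factors. For large $\ell$, one of the first $2^{3\ell}$ primes therefore keeps all distinct values distinct. Such a prime $\pi$ has $O(\ell)$ bits and can be found in time $2^{O(\ell)}$.

Tabulate the function that maps $(u,i)$ to the $i$th bit of the first $x\in\{0,1\}^\ell$ with $f(x)\equiv u\pmod\pi$, or to $0$ if there is none. This takes time $2^{O(\ell)}$, and the table has length at most $2^{b\ell}$ for a constant $b$.

A circuit of size $\sigma$ for this table gives an inverter of size $\ell\sigma+\mathrm{poly}(\ell)$. Hence $\sigma\ge2^{\gamma\ell/2}$ for large $\ell$. Given $N$, take $\ell=\lfloor(\log N)/b\rfloor$ and pad the table with dummy variables. ∎

In the other direction, (H) implies lower bounds that, to our knowledge, remain unproved.

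**Corollary 3.2.** *If a $(2,2^{-n})$-compiler exists, then some language in $\mathrm E^{\mathrm{NP}}$ requires circuits of size $2^{\Omega(\ell)}$ at all large lengths, and $\mathrm{NEXP}\not\subset\mathrm P/\mathrm{poly}$.*

*Proof.* By Theorem 2.1, (H) holds. With an NP oracle, one can find in time $2^{O(\ell)}$ the lexicographically first coins on which $\mathcal T(1^{2^\ell})$ succeeds. The resulting tables define the required language.

Next, a nondeterministic algorithm can guess successful coins for $\mathcal T$ and use (3.1) to derandomize a Merlin–Arthur verifier. Thus MA = NP. Impagliazzo, Kabanets and Wigderson (2002) proved that NEXP ⊂ P/poly implies NEXP = MA. This would give NEXP = NP, contradicting the nondeterministic time hierarchy theorem. ∎

## 4. Discussion

### 4.1. Summary of the results

Theorem 1.2 determines the assumption needed to remove decryption errors by black-box methods. The assumption does not depend on whether the initial error is constant or exponentially small, or on whether the scheme has quadratic size or a larger polynomial size. It concerns deterministic circuits only.

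The bound on the size of the scheme is essential. Without it, Corollary 2.1 rules out a compiler. With it, a compiler can avoid all errors because no small circuit can recognize the calls that it makes in a faulty run.

### 4.2. Black-box or non-black-box compilers

The necessity result applies to Definition 2.2. It does not exclude a transformation that inspects the code of the given scheme, or a perfectly correct scheme based on a specific algebraic assumption. Whether an arbitrary transformation must imply circuit lower bounds remains open. For commitments and obfuscation, we have shown only that (H) is sufficient.

Barak, Ong and Vadhan (2007) also used nondeterministic hardness to construct noninteractive witness-indistinguishable proofs. Our method does not directly apply there. It needs all copies to be determined by one short key, whereas a dishonest prover can choose each proof separately. It would be interesting to know whether (H) suffices in that setting as well.
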